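\documentclass[10pt,a4paper]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage{hyperref}

\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{notation}[lemma]{Notation}
\newtheorem{corollary}[lemma]{Corollary}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\WF}{\operatorname{WF}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\oF}{\overline{F}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
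\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\vp}{\varphi}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Finite multiplicities for small representations]{Finite multiplicities for small representations of $p$-adic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a reductive group over a $p$-adic field and $H$ an arbitrary algebraic subgroup. We prove that a representation of finite length has finite $H$-multiplicity whenever its wave front set meets $\h^{\perp}$ in an isotropic set. Over $\mathbb R$, a criterion of this kind was found in \cite{AG2}, and a non-archimedean analog was conjectured. We obtain that analog for all classical groups, and for all reductive groups in the case of closures of Richardson orbits.
\end{abstract}

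\maketitle \setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $F$ be a finite extension of $\mathbb Q_p$ and $\psi$ a non-trivial character of $F$. Let $G$ be a connected reductive $F$-group, $H\subset G$ any connected algebraic subgroup and $\chi$ a smooth character of $H(F)$. On unipotent elements $\chi$ equals $\psi\circ\eta$ for a unique homomorphism $\eta:H\to\mathbb G_a$. We write $\eta+\h^\perp\subset\g^*$ for the set of extensions of $d\eta$. Our main result says that the wave front set $\WF(\pi)\subset\g^*(F)$ controls the multiplicity of $\pi$.

\begin{theorem*}[I]
Let $\pi$ be a smooth representation of $G(F)$ of finite length, and let $\Lambda:=\WF(\pi)\cap(\eta+\h^\perp)$.\\
(i) If $\Lambda$ is empty then $\Hom_{H(F)}(\pi,\chi)=0$.\\
(ii) If $\Lambda$ meets every nilpotent orbit in an isotropic subset then
$$\dim\Hom_{H(F)}(\pi,\chi)<\infty .$$
\end{theorem*}

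The subgroup $H$ need not be reductive or spherical, and $p$ is arbitrary. A disconnected subgroup can be replaced by its identity component.

Let $\Xi\subset\g^*(\oF)$ be a closed union of nilpotent orbits. Aizenbud and Gourevitch \cite{AG2} call $G/H$ \emph{$\Xi$-spherical} if
$$\dim(\cO\cap\h^\perp)\le\tfrac12\dim\cO\quad\text{for every orbit }\cO\subset\Xi .$$
They proved that over $\mathbb R$ this implies finite multiplicity for the representations whose annihilator variety lies in $\Xi$. They conjectured the same over non-archimedean fields. From Theorem I and its proof we deduce the following cases of the conjecture. By a \emph{classical group} we mean a product of reductive groups of type $A$, symplectic groups $Sp(V)$ and special orthogonal groups $SO(V)$.

\begin{theorem*}[II]
Let $G/H$ be $\Xi$-spherical. Suppose that either\\
(a) $\Xi$ is a union of closures of Richardson orbits, or\\
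(b) $G$ is classical.\\
Then $\dim\Hom_{H(F)}(\pi,\chi)<\infty$ for every $\chi$ and every $\pi$ of finite length with $\WF(\pi)\subset\Xi$.
\end{theorem*}

For the remaining groups and non-Richardson $\Xi$ we prove finiteness only under the isotropy condition of Theorem I, and not under the dimension condition.

Here is an example. The group $GL_n$ has finitely many orbits on the product of two Grassmannians and the full flag variety. Hence, by Proposition \ref{Nilradicals} below, the invariant trilinear forms on $\pi_1\otimes\pi_2\otimes\pi_3$ form a finite dimensional space if $\WF(\pi_1)$ and $\WF(\pi_2)$ consist of matrices of square zero. The diagonal in $GL_n^3$ is not spherical for $n>2$.

The general non-archimedean finiteness theorems in the literature concern spherical subgroups. Finiteness was proven for symmetric pairs in \cite{Del} and for wavefront spherical varieties of split groups in \cite{SV}. For uniform bounds in the symmetric case see \cite{Dag}, and for a typical multiplicity one theorem see \cite{JR,AG1}. Spherical subgroups are the case of Theorem II(a) in which $\Xi$ is the whole nilpotent cone. For them the geometric lemma reduces the problem to cuspidal representations. Our subject is the case of smaller $\Xi$, where this reduction fails: the induced representation containing $\pi$ usually has a larger wave front set, and $H$ can have infinitely many orbits on the flag variety. In this range, Theorem I was known for the generalized Whittaker models of \cite{MW,Var}. For degenerate Whittaker models see \cite{GGS1,GGS2}.

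The proof builds on three older ideas. The deformation of a grading along a line $S+tZ$ was introduced for Whittaker models in \cite{GGS1,GGS2}, see also \cite{GGKPS}. We apply it to an arbitrary subgroup. The approximation of a Whittaker model by eigenspaces of compact open subgroups comes from \cite{Rod,MW}. Lowering the level of a vector by contracting a nilpotent element goes back to \cite{How}.

\subsection*{Structure of the paper}
Section \ref{Prel} collects what we need on wave front sets, gradings and equivariant sheaves. In section \ref{SecRed} we show that two operations, descent and expansion, reduce any $(G,H,\chi)$ to triples of a special form, which we call basic. In section \ref{SecI} we treat basic triples and deduce Theorem I. Section \ref{SecII} contains the proof of Theorem II.

\section{Preliminaries and notations}\label{Prel}

\begin{itemize}
\item Outside section \ref{SecII}, groups, cocharacters and elements of Lie algebras are defined over $F$ unless we say otherwise.
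\item $\varpi$ is a uniformizer of $F$. We identify $\g^*$ with $\g$ by a non-degenerate invariant symmetric form $\la\,,\ra$.
\item For a lattice $\cL\subset\g$ we put $\cL^\perp:=\{\xi\mid\psi(\la\xi,\cL\ra)=1\}$. A \textbf{ball} is a set of the form $\xi+\cL^\perp$.
\item Stabilizers of elements are denoted by subscripts, as in $H_\xi$ and $\g_\xi$.
\item The symplectic form on an orbit $\cO\ni\xi$ is given by $\omega([X,\xi],v)=\la X,v\ra$ for $v\in T_\xi\cO$.
\end{itemize}

\subsection{Triples and isotropic sets}

\begin{definition}
A \textbf{triple} $(G,H,\chi)$ consists of a connected reductive group $G$, a connected subgroup $H$ and a smooth character $\chi$ of $H(F)$.
\end{definition}

On the unipotent radical of $H$ the character $\chi$ equals $\psi\circ\eta$, for a unique homomorphism $\eta$ to $\mathbb G_a$. This homomorphism is $H$-invariant, so it extends to $H$ by zero on a Levi subgroup. Smooth characters of reductive groups are trivial on unipotent elements. Hence $\chi=\psi\circ\eta$ on all unipotent elements of $H(F)$. We denote $d\eta$ also by $\eta$.

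\begin{notation}
$\cZ:=\eta+\h^\perp=\{\xi\in\g\mid\la\xi,X\ra=\eta(X)\text{ for all }X\in\h\}$.
\end{notation}

This affine space is $H$-stable. By the definition of $\omega$, for $\xi\in\cZ\cap\cO$ we have
\begin{equation}\label{Null}
\omega([\h,\xi],\,T_\xi\cO\cap\h^\perp)=0 .
\end{equation}

\begin{definition}
A set $\Lambda\subset\g(F)$ of nilpotent elements is \textbf{isotropic} if, for every $G(F)$-orbit $\cO$, the pullback of $\omega$ under any analytic map from an open subset of $F^2$ to $\cO$ with image in $\Lambda$ is zero.
\end{definition}

This is the meaning of the hypothesis in Theorem I(ii). Subvarieties of an isotropic algebraic variety are isotropic (\cite[Proposition 1.3.30]{CG}). Therefore the $F$-points of an isotropic subvariety of a nilpotent orbit form an isotropic set.

\subsection{Wave front sets}
$ $\\
Let $\pi$ have finite length. By \cite[Theorem 16.2]{HC}, near $0\in\g(F)$ its character has an expansion
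$$\Theta_\pi(\exp Y)=\sum_{\cO}c_\cO\int_\cO\psi(\la\xi,Y\ra)\,d\mu_\cO(\xi)$$
over the finitely many nilpotent $G(F)$-orbits. The \textbf{wave front set} $\WF(\pi)$ is the closure, in the analytic topology, of the union of the orbits with $c_\cO\ne0$. Each nilpotent orbit is stable under multiplication by non-zero squares.

\begin{notation}
For a ball $B=\xi+\cL^\perp$ and a large integer $k$ put
$$\pi_k(B):=\{v\in\pi\mid\pi(\exp\varpi^{2k}Y)v=\psi(\la\xi,Y\ra)v\text{ for all }Y\in\cL\}.$$
\end{notation}

For large $k$ the set $\exp(\varpi^{2k}\cL)$ is a compact open subgroup, and $\exp\varpi^{2k}Y\mapsto\psi(\la\xi,Y\ra)$ is a character of it. In particular $\pi_k(B)$ is finite dimensional.

\begin{lemma}\label{Balls}
Fix a ball $B$, an element $g\in G(F)$ and a partition $B=\bigsqcup B_i$ into cosets of one lattice. Then for all sufficiently large $k$:\\
(i) $\pi(g)\pi_k(B)=\pi_k(\Ad(g)B)$ and $\pi_k(\varpi^2B)=\pi_{k-1}(B)$.\\
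(ii) $\pi_k(B)=\bigoplus\pi_k(B_i)$.\\
(iii) $\pi_k(B)=0$ if and only if $B\cap\WF(\pi)=\emptyset$.
\end{lemma}

\begin{proof}
Part (i) follows from the definition, as does the inclusion $\pi_k(B')\subset\pi_k(B)$ for a ball $B'\subset B$.

Let the $B_i$ be cosets of $\cL_1^\perp$, where $\cL_1\supset\cL$. By the Campbell--Hausdorff formula, for large $k$ the map $Y\mapsto\pi(\exp\varpi^{2k}Y)$ is a representation of the additive group $\cL_1$ on $\pi_k(B)$. Its decomposition into characters is (ii).

The character expansion gives $\dim\pi_k(B)=\sum c_\cO\,\mu_\cO(\varpi^{-2k}B)$. This is zero if $B$ misses $\WF(\pi)$. Otherwise $B$ meets an orbit which is maximal among those with $c_\cO\neq0$. Then some ball $B'\subset B$ meets this orbit and no other orbit with $c_\cO\ne0$, and $\pi_k(B')\ne0$.
\end{proof}

\begin{lemma}\label{Jacquet}
Let $P=MU$ be a parabolic subgroup. Then the Jacquet module $\pi_U$ satisfies $\WF(\pi_U)\subset\WF(\pi)\cap\m$.
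\end{lemma}

\begin{proof}
Recall that $\pi_U$ has finite length. We follow the proof of Jacquet's lemma. Let $\xi\in\m$ lie outside $\WF(\pi)$. Choose a lattice $\cL=\cL_+\oplus\cL_0\oplus\cL_-$ in $\fu\oplus\m\oplus\bar\fu$ such that $B=\xi+\cL^\perp$ misses $\WF(\pi)$. For large $k$ the projector onto $\pi_k(B)$ is zero. It factors as $e_+e_0e_-$, where $e_\pm$ is the average over $\exp(\varpi^{2k}\cL_\pm)$ and $e_0$ induces the projector onto $(\pi_U)_k(B\cap\m)$.

Let $v\in\pi$ have image $\bar v\in(\pi_U)_k(B\cap\m)$. There is a central element $z\in M(F)$ such that $e_-$ fixes $\pi(z)v$. The image of $0=e_+e_0e_-\pi(z)v$ in $\pi_U$ is then $z\bar v$. So $\bar v=0$, and $\xi\notin\WF(\pi_U)$ by Lemma \ref{Balls}(iii).
\end{proof}

\subsection{Gradings}
$ $\\
By a \textbf{grading} we mean a rational multiple $S$ of a cocharacter of $G$, regarded as an element of $\g$. Its eigenspaces are denoted by $\g^S_i$, $i\in\mathbb Q$. We use the notation $\g^S_{\ge i}$, $G^S_{\ge i}$, $G^S_{>i}$ and so on for their sums and the corresponding connected subgroups, and omit $S$ when it is clear.

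We recall some standard facts (see \cite[\S3.7]{CG} and \cite{GGS1}). Let $\vp$ be a nilpotent eigenvector of several commuting gradings. It lies in an $sl_2$-triple $(e,h,\vp)$, with $[h,\vp]=-2\vp$, such that $h$ commutes with these gradings and $e$ is an eigenvector of the opposite weights. For $\vp=0$ we take the zero triple. We have
$$\g=[\g,\vp]\oplus\g_e,\qquad\g_\vp\subset\g^h_{\le0}.$$
The centralizer of $h$ and $\vp$ is reductive and centralizes $e$. Every nilpotent element of the Slodowy slice $\vp+\g_e$ other than $\vp$ has a centralizer of smaller dimension than $\g_\vp$.

\subsection{Equivariant sheaves}

\begin{lemma}\label{Orbits}
Let $H$ act on a variety $X$ and let $\cF$ be an $H(F)$-equivariant $l$-sheaf on $X(F)$. For a locally closed invariant subset $Y$ let $n(Y)$ be the dimension of the space of $\chi$-equivariant distributions on $\cF|_Y$. Then $n(X(F))\le\sum_On(O)$, where $O$ runs over the $H(F)$-orbits.
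\end{lemma}

\begin{proof}
By \cite[6.8, 6.9 and 6.15]{BZ}, the orbits are locally closed, and $n(Y)=0$ if $n(O)=0$ for all $O\subset Y$. We may assume that only finitely many $n(O)$ are non-zero. For $O\subset Y$ we have $n(Y)\le n(Y\setminus\overline O)+n(O)+n(\overline O\setminus O)$, with the closure taken in $Y$. Now use induction on the number of orbits in $Y$ with $n(O)\neq0$.
\end{proof}

We will also use the theorem of Borel and Serre that the $F$-points of an $H(\oF)$-orbit form finitely many $H(F)$-orbits.

\section{Reduction to basic triples}\label{SecRed}

\subsection{Descents and expansions}

\begin{definition}
A triple is \textbf{basic} if there is an $sl_2$-triple $(e,h,\vp)$, possibly zero, such that $H=H_0\ltimes N$, where $H_0$ is reductive and centralizes the $sl_2$-triple, $G^h_{\ge2}\subset N\subset G^h_{\ge1}$, and $\eta=\la\vp,\cdot\ra$ on $\h$.
\end{definition}

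\begin{definition}
Let $P=MU$ be a proper parabolic subgroup such that $U\subset H\subset P$ and $\eta|_\fu=0$. The triple $(M,H\cap M,\chi)$ is called a \textbf{descent} of $(G,H,\chi)$.
\end{definition}

\begin{definition}
A grading $S$ is \textbf{adapted} to $(G,H,\chi)$ if $G_{>2}\subset H\subset G_{\ge0}$ and $\eta$ vanishes on $\g_{>2}$. In this case put
$$\cA:=\{\vp\in\g_{-2}\mid\la\vp,\cdot\ra=\eta\text{ on }\h\cap\g_{\ge2}\}.$$
The group $H$ acts on $\g_{-2}$ through its image in $G_0$, and preserves $\cA$.

For $\vp\in\cA(F)$ put $H^\vp:=H_\vp^\circ\,G_{\ge2}$. Let $\delta$ be the ratio of modular characters that appears in Frobenius reciprocity for distributions on the orbit $H(F)\vp$. Let $\chi^\vp$ be the character of $H^\vp(F)=H_\vp^\circ(F)G_{\ge2}(F)$ which equals $\chi\delta$ on the first factor and $\exp Y\mapsto\psi(\la\vp,Y\ra)$ on the second. The family of triples $(G,H^\vp,\chi^\vp)$, $\vp\in\cA(F)$, is called the \textbf{expansion} of $(G,H,\chi)$ along $S$.
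\end{definition}

The character $\delta$ is positive, hence trivial on unipotent elements. So the functional $\eta^\vp$ attached to $\chi^\vp$ equals $\eta$ on $\h_\vp$ and $\la\vp,\cdot\ra$ on $\g_{\ge2}$.

\begin{theorem}\label{Reduction}
Let $\cC$ be a class of triples which is stable under conjugation by $G(F)$. Suppose that\\
(1) $\cC$ contains all basic triples,\\
(2) $\cC$ contains every triple that has a descent in $\cC$,\\
(3) $\cC$ contains every triple that has an expansion all of whose members are in $\cC$.\\
Then $\cC$ contains all triples.
\end{theorem}

\subsection{Proof of the reduction theorem}
$ $\\
Call $(S,\vp)$ a \textbf{Whittaker pair for} $(G,H,\chi)$ if $S$ is a grading, $\vp\in\g^S_{-2}$,
$$G^S_{\ge2}\subset H\subset G^S_{\ge0},\qquad\text{and}\qquad\eta=\la\vp,\cdot\ra\text{ on }\g^S_{\ge2}.$$
Every triple has the Whittaker pair $(0,0)$. The member $(G,H^\vp,\chi^\vp)$ of an expansion along $S$ has the Whittaker pair $(S,\vp)$.

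Given a Whittaker pair, choose an $sl_2$-triple $(e,h,\vp)$ with $h\in\g^S_0$ and $e\in\g^S_2$. The grading $Z:=S-h$ commutes with this $sl_2$-triple. Let $H_0$ be the image of $H$ in $G^S_0$. Since $\eta$ is $H$-invariant, $H_0$ fixes $\vp$. Hence
\begin{equation}\label{Positive}
\h_0\subset\g^S_0\cap\g^h_{\le0}\subset\g^Z_{\ge0}.
\end{equation}
Call $t>0$ \textbf{critical} if $i+tj\in\{0,2\}$ for some joint eigenvalue $(i,j)$ of $(S,Z)$ on $\g$ with $j\ne0$. Let $c$ be the number of critical values if $Z$ is not central, and let $c:=\infty$ if $Z$ is central.

We prove that the triple lies in $\cC$ by induction on $(\dim G,\dim\g_\vp,c)$ in the lexicographic order.

\medskip
\noindent\emph{Case 1: $Z$ is central and $H_0$ is reductive.}
Here $S$ and $h$ have the same eigenspaces, and $N:=H\cap G_{\ge1}$ is the unipotent radical of $H$. A Levi subgroup of $H$ is also a Levi subgroup of $H_0G_{\ge1}$. So after conjugation by $G_{\ge1}(F)$ we have $H=H_0\ltimes N$.

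The restriction of $\eta$ to $\n\cap\g_1$ is $H_0$-invariant, and the form $\la\vp,[\cdot,\cdot]\ra$ on $\g_1$ is non-degenerate. Thus this restriction equals $\la\vp,[Y,\cdot]\ra$ for some $H_0$-fixed $Y\in\g_1$. The element $\exp Y$ normalizes $H$. Conjugation by it makes $\eta$ vanish on $\n\cap\g_1$ and does not change $\eta$ on $\g_{\ge2}$. The triple is now basic.

\medskip
\noindent\emph{Case 2: $Z$ is central and $H_0$ is not reductive.}
Let $R$ be the identity component of the centralizer of the $sl_2$-triple. By the Borel--Tits theorem, $H_0$ lies in a proper parabolic $F$-subgroup of $R$. So there is a non-central cocharacter $Z'$ of $R$ with $\h_0\subset\g^{Z'}_{\ge0}$. For small rational $\varepsilon>0$ the pair $(S+\varepsilon Z',\vp)$ is again a Whittaker pair for our triple. It has finite $c$, so the induction hypothesis applies.

\medskip
\noindent\emph{Case 3: $c=0$.}
The absence of critical values means that $j>0$ implies $i\ge2$, and that $j<0$ implies $i\le0$. Together with \eqref{Positive} this gives
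$$\g^Z_{>0}\subset\g^S_{\ge2}\subset\h\subset\g^Z_{\ge0}.$$
Since $\vp$ has $Z$-weight $0$, the functional $\eta$ vanishes on $\g^Z_{>0}$. Thus the triple has a descent to the proper Levi subgroup $G^Z_0$. The descent lies in $\cC$ by induction.

\medskip
\noindent\emph{Case 4: $0<c<\infty$.}
Let $t$ be the smallest critical value and put $S':=S+tZ$. By the minimality of $t$, if $i+tj>2$ then $i\ge2$, and if $i>0$ then $i+tj\ge0$. With \eqref{Positive} we get
$$\g^{S'}_{>2}\subset\g^S_{\ge2}\subset\h\subset\g^{S'}_{\ge0}.$$
Since $\vp\in\g^{S'}_{-2}$, the functional $\eta$ vanishes on $\g^{S'}_{>2}$. So $S'$ is adapted. We show that each member $(G,H^{\vp'},\chi^{\vp'})$ of the expansion along $S'$ lies in $\cC$.

The space $\g^{S'}_2\cap\g^Z_{\le0}$ is contained in $\g^S_{\ge2}$. On it both $\vp$ and $\vp'$ represent $\eta$. Therefore
$$\vp'=\vp+\sum_{j<0}\vp_j,\qquad\vp_j\in\g^{S'}_{-2}\cap\g^Z_j .$$
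We have $\vp_j\in[\vp,Y]+\g_e$ for some $Y\in\g^{S'}_0\cap\g^Z_j$. Conjugation by $\exp Y$ moves $\vp_j$ into $\g_e$, and apart from that it changes only components of lower $Z$-weight. Going through the weights $j$ in decreasing order, we conjugate $\vp'$ by an element of $G_0^{S'}(F)$ to an element $\vp''\in\vp+\g_e$. The corresponding conjugate of our member has the Whittaker pair $(S',\vp'')$.

If $\vp''\ne\vp$ then $\dim\g_{\vp''}<\dim\g_\vp$. If $\vp''=\vp$ we keep the same $sl_2$-triple. Then $S'-h=(1+t)Z$, and there are $c-1$ critical values. In both cases the induction hypothesis applies. \qed

\section{Proof of theorem I}\label{SecI}

Let $\cC$ be the class of triples for which both parts of Theorem I hold for all $\pi$. It suffices to check the three conditions of Theorem \ref{Reduction}. We check (2) and (3) in the first subsection and (1) in the second.

\subsection{Multiplicities under descent and expansion}\label{SubExp}
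$ $\\
For a descent we have $\Hom_{H(F)}(\pi,\chi)=\Hom_{(H\cap M)(F)}(\pi_U,\chi)$. By Lemma \ref{Jacquet}, the set $\Lambda$ attached to $\pi_U$ and the descent is contained in the set $\Lambda$ attached to $\pi$. The symplectic form on an $M$-orbit is the restriction of the form on the $G$-orbit containing it. This proves condition (2).

Now fix an adapted grading $S$. Denote by $\cZ^\vp$ and $\Lambda^\vp$ the sets attached to $(G,H^\vp,\chi^\vp)$ and $\pi$. We have $\cZ\subset\g_{\ge-2}$. Taking the component of weight $-2$ gives an $H$-equivariant map $\rho:\cZ\to\cA$. Condition (3) follows at once from the next three lemmas.

\begin{lemma}\label{ExpMult}
$\dim\Hom_{H(F)}(\pi,\chi)\le\sum_\vp\dim\Hom_{H^\vp(F)}(\pi,\chi^\vp)$, where $\vp$ runs over representatives of the $H(F)$-orbits in $\cA(F)$.
\end{lemma}

\begin{proof}
Every $\chi$-equivariant functional factors through the space of $G_{>2}(F)$-coinvariants of $\pi$. This space is a smooth representation of $G_{\ge2}(F)/G_{>2}(F)\cong\g_2(F)$. By Fourier transform it is the space of compactly supported sections of an $H(F)$-equivariant $l$-sheaf $\cF$ on $\g_{-2}(F)$. The stalk $\cF_\vp$ is the largest quotient of $\pi$ on which $G_{\ge2}(F)$ acts by $\exp Y\mapsto\psi(\la\vp,Y\ra)$.

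By Frobenius reciprocity, the $\chi$-equivariant distributions on the orbit of $\vp$ form the space $\Hom_{H_\vp(F)}(\cF_\vp,\chi\delta)$. It is zero for $\vp\notin\cA$, and it embeds into $\Hom_{H^\vp(F)}(\pi,\chi^\vp)$ for $\vp\in\cA$. Now apply Lemma \ref{Orbits}.
\end{proof}

\begin{lemma}\label{ExpGeom}
For $\vp\in\cA(F)$ there is a subspace $C\subset\g_2$ of dimension $\dim H\vp$ such that
$$C\times\rho^{-1}(\vp)\to\cZ^\vp,\qquad(Y,\xi)\mapsto\Ad(\exp Y)\xi$$
is an isomorphism of varieties. Consequently $\Lambda^\vp$ is empty for $\vp\notin\rho(\Lambda)$, and $\Lambda^\vp$ is isotropic if $\Lambda$ is.
\end{lemma}

\begin{proof}
For $\xi\in\vp+\g_{>-2}$, $Y\in\g_2$ and $X\in\g_{\ge0}$, comparison of weights gives
\begin{equation}\label{Shift}
\la\Ad(\exp Y)\xi,X\ra=\la\xi,X\ra-\la Y,X\cdot\vp\ra ,
\end{equation}
where $X\cdot\vp$ denotes the action on $\g_{-2}$. As $Y$ varies, the functionals $X\mapsto\la Y,X\cdot\vp\ra$ on $\h$ run over $(\h/\h_\vp)^*$. Choose $C$ mapping isomorphically onto $(\h/\h_\vp)^*$.

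The space $\cZ^\vp$ consists of the elements of $\vp+\g_{>-2}$ that agree with $\eta$ on $\h_\vp$. The fiber $\rho^{-1}(\vp)$ consists of those that agree with $\eta$ on all of $\h$. So \eqref{Shift} gives the isomorphism.

An analytic surface in $\Lambda^\vp\cap\cO$ therefore has the form $\Ad(\exp Y(x))\xi(x)$, where $\xi(x)$ is an analytic surface in $\Lambda\cap\cO$. The two pullbacks of $\omega$ coincide, by the invariance of $\omega$ and by \eqref{Null} applied to $H^\vp\supset G_{\ge2}$.
\end{proof}

\begin{lemma}\label{FinOrb}
If $\Lambda$ is isotropic then $\rho(\Lambda)$ consists of finitely many $H(F)$-orbits.
\end{lemma}

\begin{proof}
Suppose not. Then for some $G(F)$-orbit $\cO\subset\WF(\pi)$ the set $\rho(\cO\cap\cZ)$ meets infinitely many $H(\oF)$-orbits. Let $\mathbf O$ be the algebraic orbit containing $\cO$, and note that $\cO$ is open in $\mathbf O(F)$. Choose a minimal closed subvariety $D\subset\mathbf O\cap\cZ$ such that $\rho(D\cap\cO)$ meets infinitely many $H(\oF)$-orbits. By minimality, $D$ is irreducible, $D\cap\cO$ is Zariski dense in it, and the image of any dense open subset of $D$ meets infinitely many orbits.

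Let $D'\subset D$ be a smooth dense open subset on which $r:=\dim H\rho(\xi)$ is constant. Suppose that $d\rho(T_\xi D)\subset\h\cdot\rho(\xi)$ for all $\xi\in D'$. Then the map $H\times D'\to\cA$ has rank $r$ everywhere. Its image has dimension $r$, and so contains only finitely many orbits. This is impossible. Hence the inclusion fails on a non-empty Zariski open subset of $D'$, and in particular at a point of $D'\cap\cO$.

We obtain an analytic curve $\xi(x)$ in $D'\cap\cO$ such that $\vp(x):=\rho(\xi(x))$ satisfies $\dot\vp(0)\notin\h\cdot\vp(0)$. The spaces $\h\cdot\vp(x)$ have constant dimension. So for small $x$ there is an analytic function $Y(x)\in\g_2$ with
$$\la Y(x),\h\cdot\vp(x)\ra=0,\qquad\la Y(0),\dot\vp(0)\ra\ne0 .$$
By \eqref{Shift}, the surface $\Ad(\exp yY(x))\xi(x)$ lies in $\cO\cap\cZ\subset\Lambda$. At the origin,
$$\omega(\partial_y,\partial_x)=\la Y(0),\dot\xi(0)\ra=\la Y(0),\dot\vp(0)\ra\ne0 .$$
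This contradicts the isotropy of $\Lambda$.
\end{proof}

\subsection{Basic triples}
$ $\\
Let $(G,H,\chi)$ be basic, so that $\cZ=\vp+\h^\perp$. We use the grading by $h$, and let $\kappa$ be the cocharacter with differential $h$. It normalizes $H$. Consider the Kazhdan action
$$t*\xi:=t^2\Ad(\kappa(t))\xi .$$
It preserves $\cZ$ and every nilpotent orbit. Since $\n^\perp\subset\g_{\ge-1}$, it contracts $\vp+\n^\perp$ to $\vp$.

\begin{notation}
$\cI$ is the set of $H$-invariant polynomials on $\vp+\n^\perp$ which are homogeneous of positive degree for the Kazhdan action.
\end{notation}

If $\Lambda$ is empty then $\vp\notin\WF(\pi)$. So condition (1) follows from the next two lemmas.

\begin{lemma}\label{InvVanish}
If $\Lambda$ is isotropic then every $f\in\cI$ vanishes on $\Lambda$.
\end{lemma}

\begin{proof}
Extend $f$ to a polynomial on $\g$, and regard $df_\xi$ as an element of $\g$. The vector field $\xi\mapsto[df_\xi,\xi]$ is tangent to all $G$-orbits. It is also tangent to $\cZ$, because for $\xi\in\cZ$ and $X\in\h$ the invariance of $f$ gives
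$$\la[df_\xi,\xi],X\ra=\la df_\xi,[\xi,X]\ra=0 .$$
Its local analytic flow $\gamma_y$ therefore preserves $\Lambda\cap\cO$ for every orbit $\cO$. For $\xi\in\Lambda$ the surface $\gamma_y(t*\xi)$ lies in $\Lambda$. At $(y,t)=(0,1)$ we have $\omega(\partial_y,\partial_t)=df(\partial_t)=\deg f\cdot f(\xi)$. Hence $f(\xi)=0$.
\end{proof}

\begin{lemma}[Key lemma]\label{Key}$ $\\
(i) If $\vp\notin\WF(\pi)$ then $\Hom_{H(F)}(\pi,\chi)=0$.\\
(ii) If every $f\in\cI$ vanishes on $\Lambda$ then $\dim\Hom_{H(F)}(\pi,\chi)<\infty$.
\end{lemma}

Its proof uses the following description of the $H$-orbits in $\cZ$.

\begin{lemma}\label{Slice}$ $\\
(i) If every $f\in\cI$ vanishes at $\xi\in\cZ(F)$, then $\vp$ lies in the closure of $\Ad(H(F))\xi$ in the analytic topology.\\
(ii) The stabilizer of $\vp\in\cZ$ in $H$ is $H_0$. The Zariski closure of any $H$-orbit in $\cZ(\oF)$ contains a point with reductive stabilizer.
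\end{lemma}

\begin{proof}
Let $E$ be a complement to $[\n,\vp]$ in $\n^\perp$ which is stable under $H_0$ and $\kappa$. The action map
$$N\times(\vp+E)\to\vp+\n^\perp$$
is equivariant for contracting actions of $\mathbb G_m$ on both sides. Its differential at the fixed point is bijective, since $\operatorname{ad}\vp$ is injective on $\g_{\ge1}$. So it is an isomorphism, as in \cite[Lemma 2.1]{GG}.

Thus $\cI$ is the set of homogeneous $H_0$-invariants of positive degree on $E$, and a point of $\vp+E$ has the same stabilizer in $H$ as in $H_0$. An $F$-point of the null cone of $E$ is contracted to $0$ by a cocharacter of $H_0$ defined over $F$ (\cite[Corollary 4.3]{Kem}). This gives (i). Part (ii) holds because closed $H_0$-orbits in $E$ have reductive stabilizers.
\end{proof}

\begin{proof}[Proof of the key lemma]
Put $a:=\kappa(\varpi)$. For $\ell\in\Hom_{H(F)}(\pi,\chi)$ put $\ell_k:=\ell\circ\pi(a^{-k})$. This is again an eigenfunctional of $H(F)$.

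The character $\chi$ is the product of $\psi\circ\eta$ and a smooth character of $H_0(F)$. The operator $\varpi^{2k}\Ad(a^{-k})$ acts on $\g_j$ by $\varpi^{(2-j)k}$. Hence, for $X$ in a given bounded subset of $\h$ and for large $k$,
\begin{equation}\label{Equiv}
\ell_k\circ\pi(\exp\varpi^{2k}X)=\psi(\la\vp,X\ra)\,\ell_k .
\end{equation}
Fix a graded lattice $\cL=\bigoplus\cL_j$ and the ball $B:=\vp+\cL^\perp$.

\medskip
\noindent\emph{Step 1. If $\ell_k$ vanishes on $\pi_k(B)$ for all large $k$, then $\ell=0$.}

Let $v\in\pi$ and $v_k:=\pi(a^k)v$. For large $k$, every element of the group $\exp(\varpi^{2k}\cL)$ can be written as
$$g=\exp(\varpi^{2k}X)\exp(\varpi^{2k}Y),\qquad X\in\cL_{\ge2},\quad Y\in\cL_{\le1}.$$
The character defining $\pi_k(B)$ takes the value $\psi(\la\vp,X\ra)$ at $g$. The set $\varpi^{2k}\Ad(a^{-k})\cL_{\le1}$ shrinks to $0$, so for large $k$ the second factor fixes $v_k$. By \eqref{Equiv} we get $\ell_k(\pi(g)v_k)=\psi(\la\vp,X\ra)\ell(v)$. Therefore the value of $\ell_k$ on the projection of $v_k$ to $\pi_k(B)$ is $\ell(v)$. This proves Step 1.

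\medskip
Part (i) follows by choosing $B$ disjoint from $\WF(\pi)$. From now on we assume the hypothesis of (ii).

\medskip
\noindent\emph{Step 2. There is $k_0$, independent of $\ell$, with the following property. If $k>k_0$ and $\ell_{k-1}$ vanishes on $\pi_{k-1}(B)$, then $\ell_k$ vanishes on $\pi_k(B)$.}

The ball $\varpi*B=\varpi^2\Ad(a)B$ is a neighborhood of $\vp$. By Lemma \ref{Slice}(i), every point of $\Lambda$ can be moved into it by $H(F)$. The sets $\WF(\pi)$ and $\cZ(F)$ are closed, and $B$ is compact. So we can partition $B$ into finitely many cosets $B'=\xi'+\cL_1^\perp$ of one lattice, each of which has one of the following properties:\\
A. $B'\cap\WF(\pi)=\emptyset$.\\
B. $B'\cap\cZ=\emptyset$.\\
C. $\Ad(\gamma)B'\subset\varpi^2\Ad(a)B$ for some $\gamma\in H(F)$.

The partition and the elements $\gamma$ do not depend on $k$ or $\ell$. Take $k_0$ so large that Lemma \ref{Balls} applies to all the balls involved, and that \eqref{Equiv} holds on $\h\cap\cL_1$. By Lemma \ref{Balls}(ii) it is enough to show that $\ell_k$ vanishes on each $\pi_k(B')$.

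In case A this space is zero.

In case B we have $\xi'-\vp\notin\h^\perp+\cL_1^\perp$. By duality there is $X\in\h\cap\cL_1$ with $\psi(\la\xi',X\ra)\ne\psi(\la\vp,X\ra)$. The element $\exp\varpi^{2k}X$ acts on $\pi_k(B')$ by the first of these scalars, and on $\ell_k$ by the second. So $\ell_k$ vanishes on $\pi_k(B')$.

In case C, Lemma \ref{Balls}(i) gives
$$\pi(\gamma)\pi_k(B')\subset\pi_k(\varpi^2\Ad(a)B)=\pi(a)\pi_{k-1}(B).$$
Since $\ell_k\circ\pi(a)=\ell_{k-1}$, the functional $\ell_k$ vanishes on the right hand side. It is an eigenfunctional of $\gamma$, so it vanishes on $\pi_k(B')$. This proves Step 2.

\medskip
By the two steps, the map $\ell\mapsto\ell_{k_0}|_{\pi_{k_0}(B)}$ is injective. Hence
$$\dim\Hom_{H(F)}(\pi,\chi)\le\dim\pi_{k_0}(B)<\infty .$$
\end{proof}

\section{Proof of theorem II}\label{SecII}

Part (a) is a corollary of Theorem I, and we deduce it in the first subsection.

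Part (b) needs more, since the dimension condition alone does not imply isotropy. For example, let $\cO$ be the minimal orbit of $Sp(V_1\oplus V_2)$ and let $H=Sp(V_1)$, where $0<\dim V_2\le\dim V_1$. Then $\cO\cap\h^\perp=(V_2\setminus0)/\pm1$ is symplectic and has at most half the dimension of $\cO$. We get around such examples using the fact that the maximal orbits in wave front sets are special.

In this section orbits and varieties are taken over $\oF$, which we identify with $\cc$.

\subsection{Richardson orbits}

\begin{proposition}\label{Nilradicals}
Let $P\subset G_{\oF}$ be a parabolic subgroup with nilradical $\fu$, and let $\pi$ have finite length. Suppose that either\\
(i) $H$ has finitely many orbits on $G/P$ and $\WF(\pi)\subset\Ad(G(\oF))\fu$, or\\
(ii) $P$ is defined over $F$, the set $H(F)\backslash G(F)/P(F)$ is finite and $\WF(\pi)\subset\Ad(G(F))\fu(F)$.\\
Then $\Lambda$ is isotropic, and hence $\dim\Hom_{H(F)}(\pi,\chi)<\infty$, for every $\chi$.
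\end{proposition}

\begin{proof}
In both cases there are finitely many conjugates $\fu_i$ of $\fu$ such that $\Lambda\subset\bigcup_i\Ad(H(\oF))(\fu_i\cap\cZ)$. Let $\cO$ be a nilpotent orbit. Its intersection with the nilradical of a Borel subalgebra is Lagrangian (\cite[Theorem 3.3.7]{CG}). So every smooth subvariety $D\subset\cO\cap\fu_i\cap\cZ$ is isotropic. By \eqref{Null}, the pullback of $\omega$ to $H\times D$ is zero, and therefore the closure of $\Ad(H)D$ in $\cO$ is isotropic. Finitely many such varieties cover $\Lambda\cap\cO$.
\end{proof}

The closure of the Richardson orbit of $P$ is $\Ad(G)\fu$. By \cite[Theorem B]{AG2}, the space $G/H$ is $\Ad(G)\fu$-spherical if and only if $H$ has finitely many orbits on $G/P$. The proof above applies equally to a finite union of such closures. This proves Theorem II(a).

\subsection{Classical groups}
$ $\\
Let $G$ be classical. Its Levi subgroups are then classical too. Denote by $\Xi_\pi$ the Zariski closure of $\WF(\pi)$.

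\begin{theorem}\label{Special}
For $\pi$ of finite length, $\Xi_\pi$ is a union of closures of special nilpotent orbits.
\end{theorem}

In type $A$ all orbits are special. For irreducible representations of symplectic and orthogonal groups this is the theorem of M{\oe}glin \cite{Moe}. For arbitrary $p$ see \cite[\S11]{JLS}, together with \cite{MW,Var}. The statement passes to external tensor products and, by Lemma \ref{Balls}(iii), to representations of finite length.

\begin{notation}
For a triple and a representation $\pi$ put
$$d:=\max_{\cO\subset\Xi_\pi}\big(\dim(\cO\cap\cZ)-\tfrac12\dim\cO\big),$$
where $\dim\emptyset=-\infty$.
\end{notation}

The next theorem plays the role of Bernstein's inequality.

\begin{theorem}\label{Bernstein}
Let $G$ be classical. If $\Hom_{H(F)}(\pi,\chi)$ is non-zero then $d\ge0$. If it is infinite dimensional then $d\ge1$.
\end{theorem}

This implies Theorem II(b). Indeed, the asymptotic cone of $\cO\cap\cZ$ has the same dimension as $\cO\cap\cZ$ and lies in $\overline\cO\cap\h^\perp$. So $d\le0$ when $G/H$ is $\Xi_\pi$-spherical.

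We deduce Theorem \ref{Bernstein} from the following geometric statement, which is proven in the next subsection.

\begin{proposition}\label{Local}
Let $(G,H,\chi)$ be basic, with $G$ classical. Suppose that $\xi\in\Xi_\pi\cap\cZ$ has reductive stabilizer in $H$. Then $d\ge0$. If moreover $f(\xi)\ne0$ for some $f\in\cI$, then $d\ge1$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{Bernstein}]
We apply Theorem \ref{Reduction} to the class of triples for which either $G$ is not classical or the assertion holds for all $\pi$.

(1) Let the triple be basic. If the multiplicity is non-zero then $\vp\in\WF(\pi)$ by the key lemma, and we apply Proposition \ref{Local} to $\vp$. If the multiplicity is infinite, then some $f\in\cI$ is non-zero at a point of $\Lambda$. By Lemma \ref{Slice}(ii) it is also non-zero at a point of $\Xi_\pi\cap\cZ$ with reductive stabilizer. So $d\ge1$.

(2) Consider a descent, and let $\cO_M\subset\Xi_{\pi_U}$ be an $M$-orbit. By Lemma \ref{Jacquet} the $G$-orbit $\cO\supset\cO_M$ lies in $\Xi_\pi$. For $\xi\in\cO_M$ the spaces $[\fu,\xi]$ and $[\bar\fu,\xi]$ are dual under $\omega$. So the subset $\Ad(U)\xi$ of $\xi+\fu$ has dimension $\frac12(\dim\cO-\dim\cO_M)$. Since $\Ad(U)(\cO_M\cap\cZ)\subset\cO\cap\cZ$, the number $d$ is at least the corresponding number for $\pi_U$ and the descent.

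(3) Consider an expansion. By Lemma \ref{ExpGeom}, for every orbit $\cO$,
$$\dim(\cO\cap\cZ^\vp)=\dim(\cO\cap\rho^{-1}(\vp))+\dim H\vp=\dim(\cO\cap\rho^{-1}(H\vp)).$$
Thus $d$ is at least the number $d^\vp$ attached to any member. In view of Lemma \ref{ExpMult}, only one case remains: infinitely many $H(F)$-orbits in $\cA(F)$ give a non-zero multiplicity. Then infinitely many $H(\oF)$-orbits have $d^\vp\ge0$. So for some $\cO\subset\Xi_\pi$ the variety $\cO\cap\cZ$ contains infinitely many disjoint subvarieties of dimension at least $\frac12\dim\cO$. Hence $d\ge1$.
\end{proof}

\subsection{Zero fibers of moment maps}
$ $\\
It remains to prove Proposition \ref{Local}. We start with a linear version.

\begin{definition}
Let $W$ be a symplectic representation of a connected reductive group $R$. Split its non-zero weights, counted with multiplicity, into pairs $\pm\lambda$. We call $W$ \textbf{even} if $\sum_{\pm\lambda}\la\lambda,y\ra\equiv0\pmod2$ for every $y$ in the coroot lattice, where the sum has one term for each pair.
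\end{definition}

Evenness is preserved by restriction to a connected reductive subgroup, since the coroots of the subgroup lie in the coroot lattice of $R$. It is not affected by adding or removing a summand of the form $E\oplus E^*$, since the sum of the weights of $E$ vanishes on coroots.

\begin{lemma}\label{Linear}
Let $W$ be even, with quadratic moment map $\mu:W\to\fr^*$. Then
$$\dim\mu^{-1}(0)\ge\tfrac12\dim W+\tfrac12\dim W^R .$$
\end{lemma}

\begin{proof}
Splitting off $W^R$, we may assume that it is zero. Fix a maximal torus and a Borel subgroup $T\subset B\subset R$. Let $W_+$ be the sum of a Lagrangian subspace of $W^T$ and the weight spaces that are positive on a generic dominant cocharacter. It is a $B$-stable Lagrangian, so $\mu(W_+)\subset\fb^\perp$. Let $q$ be the product of the non-zero weights of $W/W_+$.

We claim that $q$ is invariant under the Weyl group. A reflection $s_\alpha$ sends $q$ to $\pm q$. The sign is $(-1)^{n}$, where $n$ is the number of pairs $\pm\lambda$ proportional to $\alpha$. In the sum $\sum_{\pm\lambda}\la\lambda,\alpha^\vee\ra$, the pairs that are not fixed by $s_\alpha$ cancel modulo $2$. So by evenness, the number of pairs proportional to $\alpha$ with odd $\la\lambda,\alpha^\vee\ra$ is even. The remaining pairs proportional to $\alpha$ come from the odd dimensional constituents of $W^{(\ker\alpha)^\circ}$ under the root $SL_2$. This representation is symplectic, so such constituents have even multiplicity. Thus $n$ is even, which proves the claim.

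Let $\mathbb G_m$ act on $W$ by scalars, with weight $\hbar$. On $R\times^BW_+$ the map $\mu$ defines an equivariant section of the vector bundle with fiber $\fb^\perp=(\fr/\fb)^*$, twisted by $2\hbar$. The localized top Chern class of this section has dimension $\dim W_+$. Push it forward under the proper map $R\times^BW_+\to W$. We get a $T\times\mathbb G_m$-equivariant Borel--Moore class of complex dimension $\dim W_+$ on $\mu^{-1}(0)$. Such a class must be zero if $\dim\mu^{-1}(0)<\dim W_+$.

By the localization formula on $R/B$, the image of this class in $H^*_{T\times\mathbb G_m}(W)$ is
$$\sum_{w}w\Big(\prod_{\lambda}(\lambda+\hbar)\prod_{\beta}\frac{2\hbar-\beta}{\beta}\Big).$$
Here $w$ runs over the Weyl group, $\lambda$ over the weights of $W/W_+$ and $\beta$ over the weights of $\fr/\fb$. The coefficient of $\hbar^{\dim W^T/2}$ is $\pm\sum_wwq$. It is non-zero by the claim.
\end{proof}

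The tangent space to an orbit need not be even. The next lemma corrects this by passing to a larger orbit. The local model that it uses is the one for special pieces in \cite{KP}.

\begin{lemma}\label{Model}
Let $G$ be classical, let $\cO\subset\Xi_\pi$ be an orbit and $\xi\in\cO$. Let $R$ be the identity component of the centralizer of an $sl_2$-triple $(e,h,\xi)$. Then there exist an even representation $\cY$ of $R$, an invariant holomorphic symplectic form on the germ $(\cY,0)$, and an equivariant Poisson map $\Phi:(\cY,0)\to(\g,\xi)$ with finite fibers, such that\\
(i) the image of $\Phi$ lies in the closure of an orbit $\cO'\subset\Xi_\pi$ with $\dim\cO'=\dim\cY$,\\
(ii) the image of $d\Phi_0$ is $T_\xi\cO$.
\end{lemma}

\begin{proof}
By Theorem \ref{Special}, $\cO$ lies in the closure of a special orbit contained in $\Xi_\pi$. We take for $\cO'$ the smallest special orbit whose closure contains $\cO$. We can then treat the factors of $G$ one at a time. As a representation of $R$,
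$$T_\xi\cO\cong\g^h_1\oplus\bigoplus_{j\ge2}\big(\g^h_j\oplus(\g^h_j)^*\big).$$
Let $M_i$ be the multiplicity space of the Jordan block of size $i$ of $\xi$.

In type $A$ the representation $\g^h_1$ is a sum of terms $\Hom(M_i,M_j)\oplus\Hom(M_j,M_i)$. So $T_\xi\cO$ is even and $\cO'=\cO$. In this case we put $V:=0$.

In the symplectic and orthogonal cases each $M_i$ carries a symplectic or a symmetric form, according to the parity of $i$. The group $R$ is the product of the connected isometry groups, and
$$\g^h_1\cong\bigoplus_{M_i\text{ symplectic}}\ \bigoplus_{M_j\text{ orthogonal}}(M_i\otimes M_j)^{\oplus\min(i,j)}.$$
Call $i$ \emph{bad} if $M_i\ne0$ is symplectic and $\sum_j\min(i,j)\dim M_j$ is odd, the sum being over orthogonal $M_j$. Put $V:=\bigoplus_{i\text{ bad}}M_i$. Then $T_\xi\cO\oplus V$ is even.

For $Sp$, an odd part $i$ is bad if an odd number of even parts are larger than $i$. For $SO$, an even part $i$ is bad if an odd number of odd parts are smaller than $i$. The partition of $\cO'$ is obtained by replacing one pair $(i,i)$ by $(i+1,i-1)$ for each bad $i$ (see \cite[\S6.3]{CM} and \cite[\S11]{JLS}). By the dimension formula \cite[Corollary 6.1.4]{CM}, each replacement adds $\dim M_i$ to the dimension of the orbit. So $\dim\cO'=\dim\cO+\dim V$.

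Let $\mu:V\to\fr\subset\g_e$ be the moment map. It has finite fibers. Let $V'\subset V$ be the open $R$-orbit. For $v\in V'$ the element $\mu(v)$ is a nilpotent of rank one on each bad $M_i$. So $\xi+\mu(v)\in\cO'$ by the Clebsch--Gordan formula. Choose an $R$-stable complement $\mathfrak c$ to $\g_\xi$ in $\g$, and put
$$\cY:=\mathfrak c\oplus V,\qquad\Phi(Y,v):=\Ad(\exp Y)(\xi+\mu(v)).$$
Since $\g=[\mathfrak c,\xi]\oplus\g_e$, this map has finite fibers near $0$. It satisfies (i) and (ii).

It remains to construct the form. Pull back the form of $\cO'$ to $G\times V'$ by the map $(g,v)\mapsto\Ad(g)(\xi+\mu(v))$. In left invariant coordinates, its value on tangent vectors $(X,u)$ and $(X',u')$ is
$$\la\xi+\mu(v),[X,X']\ra+\la X,d\mu(u')\ra-\la X',d\mu(u)\ra+\omega_V(u,u').$$
Here $\omega_V$ is the symplectic form of $V$, and we used that $R$ is transitive on $V'$ and $\la\xi,\fr\ra=0$. This expression extends holomorphically to $G\times V$. Since $d\mu_0=0$, the resulting form on $\cY$ is non-degenerate at $0$. For this form $\Phi$ is a local symplectomorphism to $\cO'$ on a dense open set. Hence $\Phi$ is Poisson.
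\end{proof}

\begin{proof}[Proof of Proposition \ref{Local}]
The reductive group $R':=H_\xi^\circ$ lies in a Levi subgroup of $G_\xi$, so it centralizes an $sl_2$-triple through $\xi$. Apply Lemma \ref{Model} to this $sl_2$-triple. The map $\Phi$ is the moment map of an infinitesimal action of $\g$ on $(\cY,0)$. This action extends the linear action of $\fr$, because $\Phi$ is equivariant and generically a local isomorphism onto $\cO'$. The germ $D:=\Phi^{-1}(\cZ)$ is stable under $\h$.

Choose an $R'$-stable complement $\fk$ to $\h_\xi$ in $\h$. The subspace $\fk\cdot0\subset T_0\cY$ has dimension $\dim\fk$. It is isotropic because $\eta$ vanishes on $[\h,\h]$. So the equations $\la\Phi,X\ra=\eta(X)$, $X\in\fk$, define a smooth $R'$-stable germ $\cY_1$ with tangent space $(\fk\cdot0)^\perp\supset\fk\cdot0$.

Linearize the action of $R'$ on $\cY_1$ and choose a stable submanifold $\Sigma\subset\cY_1$ through $0$ whose tangent space $W$ is a complement to $\fk\cdot0$. Then $\Sigma$ is symplectic and $T_0\cY\cong W\oplus\fk\oplus\fk^*$. Thus $W$ is an even representation of $R'$.

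By the equivariant Darboux theorem, $\Sigma\cong(W,0)$ as a symplectic germ with an action of $R'$. The moment map $(\Phi-\eta)|_{\h_\xi}$ vanishes at $0$, so it corresponds to the quadratic moment map of $W$. Its zero fiber is $D\cap\Sigma$. Sweeping $D\cap\Sigma$ by the flows of $\fk$ and using Lemma \ref{Linear}, we get
$$\dim D\ge\dim\fk+\tfrac12\dim W+\tfrac12\dim W^{R'}=\tfrac12\dim\cO'+\tfrac12\dim W^{R'}.$$
The map $\Phi:D\to\overline{\cO'}\cap\cZ$ has finite fibers. Every orbit in $\overline{\cO'}$ lies in $\Xi_\pi$ and has dimension at most $\dim\cO'$. Hence $d\ge\frac12\dim W^{R'}\ge0$.

Finally, suppose that $f(\xi)\ne0$ for some $f\in\cI$. Since $\h_\xi$ fixes $0$, we have $T_0\cY_1=d\Phi_0^{-1}(\h^\perp)$. So $df_\xi\circ d\Phi_0$ is an $R'$-invariant functional on $T_0\cY_1$, and it vanishes on $\fk\cdot0$. The velocity of the curve $t*\xi$ at $t=1$ lies in $T_\xi\cO\cap\h^\perp$. By Lemma \ref{Model}(ii) it comes from a vector in $T_0\cY_1$, and on this vector our functional equals $\deg f\cdot f(\xi)\ne0$. Thus $W$ has a non-zero invariant functional. The symplectic space $W^{R'}$ is therefore non-zero, and $d\ge1$.
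\end{proof}

\end{document}
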